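\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.} }
\newcommand{\substep}[1]{\medskip\noindent\textit{Substep #1.} }

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\title[Sharp $(p,q)$-growth threshold in the plane]{The sharp $(p,q)$-growth threshold for vectorial minimizers in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider local minimizers $u:\Omega\subset\R^2\to\R^N$ of $\int F(\nabla u)\,dx$, where the eigenvalues of $D^2F(\xi)$ lie between multiples of $(1+|\xi|)^{p-2}$ and $(1+|\xi|)^{q-2}$. We prove that $\nabla u$ is H\"older continuous if $q\leq 3p$. For all $p>1$, $q>3p$ and $N\geq4$ we construct a smooth integrand of this class and a minimizer with unbounded gradient. In particular, a smooth, uniformly convex integrand of quadratic growth can have a singular minimizer in two dimensions. We also show that the singular set has Hausdorff dimension zero for all $p$ and $q$.
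\end{abstract}

\maketitle

\section{Introduction}

This paper is about the interior regularity of local minimizers $u:\Omega\to\R^N$ of
\begin{equation}\label{eq:int}
\int_\Omega F(\nabla u)\,dx,
\end{equation}
where $\Omega\subset\R^2$ is open and $N\geq1$. We write $\jb{\xi}:=(1+|\xi|^2)^{1/2}$ and assume that $F\in C^2(\R^{N\times2})$ satisfies
\begin{equation}\label{ass}
\nu\jb{\xi}^{p-2}|\zeta|^2\leq D^2F(\xi)\zeta\cdot\zeta\leq L\jb{\xi}^{q-2}|\zeta|^2\qquad\mbox{for all $\xi,\zeta\in\R^{N\times2}$},
\end{equation}
with $0<\nu\leq L<\infty$ and $1<p\leq q<\infty$. In the uniformly elliptic case $p=q$, minimizers have H\"older continuous gradients and are smooth if $F$ is smooth. This goes back to Morrey, see \cite{Mor}. For systems it is special to the plane: in every dimension $d\geq3$ there are singular minimizers, see \cite{Nec,SY00,SY02,MS16}.

\smallskip

For $p<q$ the problem is nonuniformly elliptic, and a basic question since the work of Marcellini \cite{Mar89,Mar91} is how large $q/p$ may be; see the survey \cite{MR21}. Bella and Sch\"affner found the optimal integrability conditions on degenerate coefficients under which solutions of scalar linear and $p$-Laplace type equations are locally bounded \cite{BS21,BS22}. With the same ideas they proved that scalar minimizers in dimension $d\geq3$ are locally Lipschitz if
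\begin{equation}\label{eq:BS}
\frac qp<1+\frac2{d-1},
\end{equation}
see \cite{BS20,BS24}. Sch\"affner \cite{Sch24} extended this to scalar minimizers in the plane, where \eqref{eq:BS} reads $q<3p$. His proof uses the maximum principle, and he asked for an argument that applies to systems. For systems in the plane, the best result we know under \eqref{ass} is that of Bildhauer and Fuchs \cite{BF03}, who proved full regularity for $q<2p$. We determine the exact range. The first half of the answer is

\begin{theorem}\label{T:1}
Let $\Omega\subset\R^2$ be open, let $N\geq1$, and let $F\in C^2(\R^{N\times2})$ satisfy \eqref{ass} with
\begin{equation}\label{pqcond}
1<p\leq q\leq 3p.
\end{equation}
Then every local minimizer of \eqref{eq:int} belongs to $C^{1,\alpha}_{\loc}(\Omega;\R^N)$ for all $\alpha\in(0,1)$. If $F$ is smooth, then so is every local minimizer.
\end{theorem}

\begin{remark}
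A large part of this regularity needs no relation between $p$ and $q$. Theorem~\ref{T:est} below shows, for all $1<p\leq q<\infty$, that $\jb{\nabla u}^{\frac{p-2}2}\nabla u\in W^{1,2}_\loc$ and that $u$ is regular outside a closed set of Hausdorff dimension zero. For earlier higher integrability and differentiability results for systems, all of which restrict $q/p$, see \cite{ELM99,CKP14,Sch21}.
\end{remark}

\begin{remark}
De Filippis, Koch and Kristensen \cite{DKK} proved regularity in the plane for all $2\leq p\leq q$ under an additional condition that bounds $D^2F$ in terms of $DF$. Theorem~\ref{T:negative} below shows that such a condition cannot simply be dropped.
\end{remark}

Theorem~\ref{T:1} is proved in Section~\ref{sec:positive}. As in \cite{BS21,BS22}, we localize on well-chosen curves. We combine this with a bound on the stress $DF(\nabla u)$ that comes from convex duality and with fractional difference quotients, two tools taken from \cite{CKP14}. This gives second derivatives for every $q$. A pair of differential inequalities for the energy and for the mean of $\nabla u$ on concentric squares then takes the place of the maximum principle.

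The second half of the answer is that \eqref{pqcond} is optimal for every $p>1$. We identify $\R^2$ with $\C$ and $\R^N$ with $\C^2\times\R^{N-4}$.

\begin{theorem}\label{T:negative}
Let $N\geq4$, $p>1$ and $q>3p$, and set $a:=\frac2{q-p}$. There exist $r_0\in(0,1)$, $C\geq1$ and an integrand $F\in C^\infty(\R^{N\times2})$ that satisfies \eqref{ass} and
\begin{equation}\label{eq:standard}
C^{-1}\jb{\xi}^p\leq F(\xi)\leq C\jb{\xi}^p\qquad\mbox{for all $\xi\in\R^{N\times2}$},
\end{equation}
such that
\begin{equation}\label{def:u}
u(z)=\biggl(z\,\Bigl(\log\frac1{|z|}\Bigr)^{a},\ \frac{z^2}{|z|}\Bigl(\log\frac1{|z|}\Bigr)^{a-1},\ 0\biggr)
\end{equation}
is a local minimizer of \eqref{eq:int} in $B_{r_0}$. In particular, $|\nabla u(z)|\to\infty$ as $z\to0$.
\end{theorem}

For $p=2$ the integrand is smooth, uniformly convex and of quadratic growth. Hence Morrey's theorem fails if the upper bound on $D^2F$ is replaced by the corresponding bound on $F$. To our knowledge, no singular minimizer of a smooth uniformly convex integrand was known in two dimensions. Theorem~\ref{T:negative} makes no claim for $N\leq3$.

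The second component of \eqref{def:u} is a logarithmic modification of the planar version of the one-homogeneous map used by \v Sver\'ak and Yan \cite{SY00}. From their work, and from Mooney and Savin \cite{MS16}, we take the strategy of prescribing $F$ and $DF$ on the image of $\nabla u$ and extending afterwards. Homogeneous maps cannot be singular minimizers here, because of Theorem~\ref{T:est}, and the new point is the interplay of the two components. The first one makes the gradient drift to infinity, but its stress violates convexity in the angular direction. The second one has a small gradient and a large stress, and it supplies the missing convexity exactly when $ap<1$, that is, when $q>3p$.

We close the introduction by returning to linear equations with unbounded coefficients. For $p=2$ and $u$ as in Theorem~\ref{T:negative}, the derivative $w=\partial_1u$ is an unbounded distributional solution with finite energy of the system
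$$
\nabla\cdot(A\nabla w)=0,\qquad A:=D^2F(\nabla u),\qquad \nu\leq A(z)\leq C\Bigl(\log\frac1{|z|}\Bigr)^2.
$$
For a single equation in the plane, weak solutions in the sense of \cite{BS22} are locally bounded as soon as $A$ and $A^{-1}$ are integrable, see \cite[Proposition~1]{BS22}. So the threshold $q=3p$, which is the case $d=2$ of \eqref{eq:BS}, cannot be reached for systems through a bound of that type. It is nevertheless the correct one.

\section{Regularity, proof of Theorem~\ref{T:1}}\label{sec:positive}

We use the following standard notion of minimality.

\begin{definition}\label{def:min}
A map $u\in W^{1,1}_\loc(\Omega;\R^N)$ is a local minimizer of \eqref{eq:int} if $F(\nabla u)\in L^1_\loc(\Omega)$ and
$$
\int_{\Omega'}F(\nabla u)\,dx\leq\int_{\Omega'}F(\nabla u+\nabla\varphi)\,dx\qquad\mbox{for all open $\Omega'\Subset\Omega$ and all $\varphi\in W_0^{1,1}(\Omega';\R^N)$}.
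$$
\end{definition}

Set $V_p(\xi):=\jb{\xi}^{\frac{p-2}2}\xi$. The main result of this section is

\begin{theorem}\label{T:est}
Let $\Omega\subset\R^2$ be open, let $F\in C^2(\R^{N\times2})$ satisfy \eqref{ass} with $1<p\leq q<\infty$, and let $u$ be a local minimizer of \eqref{eq:int}. Then:
\begin{enumerate}
\item[(i)] $V_p(\nabla u)\in W^{1,2}_\loc(\Omega)$. In particular, $\nabla u\in L^m_\loc(\Omega)$ for all $m<\infty$ and $\nabla\cdot DF(\nabla u)=0$.
\item[(ii)] There is a relatively closed set $\Sigma\subset\Omega$, with $\mathcal H^s(\Sigma)=0$ for all $s>0$, such that $\nabla u$ is H\"older continuous near each point of $\Omega\setminus\Sigma$. If $q\leq3p$, then $\Sigma=\emptyset$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:1}]
By Theorem~\ref{T:est}, $\nabla u$ is continuous and $u\in W^{2,2}_\loc$. Thus $\partial_ku$ solves the linear system $\nabla\cdot(D^2F(\nabla u)\nabla\partial_ku)=0$, whose coefficients are continuous and positive definite. Linear theory gives $\partial_ku\in C^{0,\alpha}_\loc$ for all $\alpha<1$, and Schauder estimates give smoothness if $F$ is smooth; see \cite[Chapter~5]{GM}.
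\end{proof}

We prepare the proof of Theorem~\ref{T:est}. Increasing $q$ preserves \eqref{ass}, and subtracting an affine function from $F$ does not change the local minimizers. For the rest of this section we therefore assume
\begin{equation}\label{eq:normal}
q\geq3p,\qquad F(0)=0,\qquad DF(0)=0.
\end{equation}
The letter $c$ denotes positive constants that depend only on $N,p,q,\nu,L$, and $q':=\frac q{q-1}$. The map $V_p$ is a diffeomorphism, $|DV_p(\xi)\zeta|$ is comparable to $\jb{\xi}^{\frac{p-2}2}|\zeta|$, and $1+|V_p(\xi)|$ is comparable to $\jb{\xi}^{p/2}$. Integrating \eqref{ass} along segments gives $F\geq0$ and
\begin{equation}\label{eq:F}
\jb{\xi}^p\leq c(1+F(\xi)),\qquad F(\xi)\leq c\jb{\xi}^q,\qquad |V_p(\xi)-V_p(\zeta)|^2\leq c\,(DF(\xi)-DF(\zeta))\cdot(\xi-\zeta).
\end{equation}
By convexity, $DF(\xi)\cdot\xi\geq0$ and $DF(\xi)\cdot\zeta\leq c\jb{\zeta}^q+DF(\xi)\cdot\xi$ for all $\zeta$. Optimizing in $\zeta$ yields
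\begin{equation}\label{eq:dual}
|DF(\xi)|^{q'}\leq c\,(1+DF(\xi)\cdot\xi).
\end{equation}

We write $Q_r(x):=x+(-r,r)^2$ and $S_r(x):=\partial Q_r(x)$, and we omit the center when it is clear. Note that $\int_{Q_R}f=\int_0^R\int_{S_r}f\,dr$. Given $u$, we abbreviate
$$
V:=V_p(\nabla u),\qquad\sigma:=DF(\nabla u),\qquad G:=\sum_{k=1}^2D^2F(\nabla u)\partial_k\nabla u\cdot\partial_k\nabla u.
$$
We call $u\in W^{1,1}_\loc$ a \emph{strong solution} if $V\in W^{1,2}_\loc$ and $\nabla\cdot\sigma=0$. In that case $V\in L^m_\loc$ for all $m<\infty$. By the chain rule, $\nabla u$ and $\sigma$ belong to $L^m_\loc\cap W^{1,3/2}_\loc$ for all $m<\infty$, and \eqref{ass} implies
\begin{equation}\label{eq:G}
|\nabla V|^2+\jb{\nabla u}^{p-2}|\nabla^2u|^2+\jb{\nabla u}^{2-q}|\nabla\sigma|^2\leq c\,G.
\end{equation}

\begin{lemma}[Energy inequality]\label{L:energy}
Let $u$ be a strong solution in $\Omega$. Then $G\in L^1_\loc(\Omega)$. Moreover, for every $x\in\Omega$ and almost every $r$ with $Q_r(x)\Subset\Omega$,
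\begin{equation}\label{eq:energy}
\int_{Q_r(x)}G\leq\int_{S_r(x)}|\nabla\sigma|\,|\nabla u-\xi|\qquad\mbox{for all $\xi\in\R^{N\times2}$}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta\geq0$ be Lipschitz with compact support, and let $\Delta_h$ be the difference quotient in direction $e_k$. Since $\Delta_h\sigma$ is divergence free,
$$
\int\eta\,\Delta_h\sigma\cdot\Delta_h\nabla u=-\int\Delta_h\sigma\cdot\bigl((\Delta_hu-\xi e_k)\otimes\nabla\eta\bigr).
$$
As $h\to0$, we have $\Delta_h\sigma\to\partial_k\sigma$ and $\Delta_h\nabla u\to\partial_k\nabla u$ in $L^{3/2}_\loc$, and $\Delta_hu\to\partial_ku$ in $L^3_\loc$. The integrand on the left is nonnegative. Fatou's lemma and summation over $k$ give $\int\eta G\leq\int|\nabla\sigma||\nabla u-\xi||\nabla\eta|$. Now let $\eta$ be a piecewise affine function of $|\cdot-x|_\infty$ that equals $1$ on $Q_r(x)$ and $0$ outside $Q_{r+\e}(x)$, and let $\e\to0$. This proves \eqref{eq:energy} for almost every $r$ and all rational $\xi$, hence for all $\xi$.
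\end{proof}

The same cut-off functions show the following. If $\tau\in L^2_\loc$ is divergence free and $w\in W^{1,2}_\loc$, then for almost every $r$, with $n$ the outer normal,
\begin{equation}\label{eq:parts}
\int_{Q_r}\tau\cdot\nabla w=\int_{S_r}(w-\bar w)\cdot\tau n\qquad\mbox{for all $\bar w\in\R^N$}.
\end{equation}
The next lemma plays the role of the radial optimization in \cite[Lemma~1]{BS22}. It needs information on only some of the radii.

\begin{lemma}[Good radii]\label{L:ode}
Let $\beta>1$, $A\geq0$ and $B,\ell>0$, and let $I:[\rho,R]\to[0,\infty)$ be nondecreasing and absolutely continuous. If $I\leq A+(BI')^{1/\beta}$ on a set of measure at least $\ell$, then
$$
I(\rho)\leq A+\Bigl(\frac B{(\beta-1)\ell}\Bigr)^{\frac1{\beta-1}}.
$$
\end{lemma}

\begin{proof}
We may assume $I(\rho)>A$. Then $J:=(I-A)^{1-\beta}$ is positive and nonincreasing, and $-J'\geq(\beta-1)/B$ on the given set. Hence $J(\rho)\geq(\beta-1)\ell/B$.
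\end{proof}

\begin{proposition}[A priori estimate]\label{P:apriori}
Let $u$ be a strong solution in $Q_1$ with $\mathcal E:=\int_{Q_1}\jb{\nabla u}^p<\infty$. Then
$$
\int_{Q_{1/4}}G\leq c\,\mathcal E^{\frac{q^2}{p-1}}.
$$
\end{proposition}

\begin{proof}
Note that $\mathcal E\geq1$.

\step1 Bound on the stress. We claim that
\begin{equation}\label{eq:stress}
\int_{Q_{3/4}}|\sigma|^{q'}\leq c\,\mathcal E^q.
\end{equation}
Let $I(r):=\int_{Q_r}(1+\sigma\cdot\nabla u)$. For almost every $r$, the oscillation of $u$ on $S_r$ is at most $\int_{S_r}|\nabla u|$. Hence \eqref{eq:parts}, H\"older's inequality and \eqref{eq:dual} give, for almost every $r\in(\frac34,\frac78)$,
$$
I(r)\leq4+\int_{S_r}|\nabla u|\int_{S_r}|\sigma|\leq4+c\,I'(r)^{1/q'}\int_{S_r}|\nabla u|.
$$
By Chebyshev's inequality, $\int_{S_r}|\nabla u|\leq16\mathcal E$ on a set of such radii of measure at least $\frac1{16}$. Lemma~\ref{L:ode} with $\beta=q'$ yields $I(\frac34)\leq c\,\mathcal E^q$, and \eqref{eq:stress} follows from \eqref{eq:dual}.

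\step2 Half a derivative. For $|y|<r$, let $\ell_1(r,y):=(-r,r)\times\{y\}$ and $\ell_2(r,y):=\{y\}\times(-r,r)$. For $r\in[\frac12,\frac34]$ define
$$
\mathcal N(r):=\sum_{i=1}^2\int_{-r}^r\|\jb{\nabla u}\|_{L^q(\ell_i(r,y))}^p\,dy.
$$
Then $1\leq\mathcal N(r)\leq\mathcal N(\frac34)<\infty$. Let $\frac12\leq\rho<R\leq\frac34$, $\delta:=\frac12(R-\rho)$, $h\in(0,\delta)$ and $k\in\{1,2\}$, and write $\tau_hw:=w(\cdot+he_k)-w$. We claim that
\begin{equation}\label{eq:half}
\int_{Q_\rho}|\tau_hV|^2\leq c\,h\,\delta^{-2}\mathcal E^{q}\mathcal N(R)^{1/p}.
\end{equation}
By \eqref{eq:F} and \eqref{eq:parts}, for almost every $r\in(\rho,\rho+\delta)$,
\begin{equation}\label{eq:half1}
\int_{Q_\rho}|\tau_hV|^2\leq c\int_{Q_r}\tau_h\sigma\cdot\tau_h\nabla u\leq c\,\|\tau_h\sigma\|_{L^{q'}(S_r)}\|\tau_hu\|_{L^q(S_r)}.
\end{equation}
The inequalities of Minkowski and Jensen give
$$
\|\tau_hu\|_{L^q(S_r)}^p\leq h^p\int_0^1\|\nabla u\|_{L^q(S_r+\lambda he_k)}^p\,d\lambda.
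$$
Each side of $S_r+\lambda he_k$ lies in one of the segments $\ell_i(R,y)$, with $y=\pm r$ or $y=\pm r+\lambda h$. Integrating in $r$, and using $p\leq q$ and \eqref{eq:stress}, we find
$$
\int_\rho^{\rho+\delta}\|\tau_hu\|_{L^q(S_r)}^p\,dr\leq c\,h^p\mathcal N(R),\qquad\int_\rho^{\rho+\delta}\|\tau_h\sigma\|_{L^{q'}(S_r)}^{q'}\,dr\leq c\,\mathcal E^q.
$$
On a set of radii of positive measure, both integrands are at most three times their averages. Using such a radius in \eqref{eq:half1} proves \eqref{eq:half}.

\step3 Higher integrability on lines. We claim that
\begin{equation}\label{eq:N}
\mathcal N(\tfrac12)\leq c\,\mathcal E^{\frac{qp}{p-1}}.
\end{equation}
Let $m:=\frac{2q}p$ and $s:=\frac12-\frac1m\in(0,\frac12)$. We use the embedding $W^{s,2}(J)\subset L^m(J)$ on the interval $J=(-\rho,\rho)$, see \cite[Theorem~6.7]{DPV}. Treating increments larger and smaller than $\delta$ separately in the Gagliardo seminorm, we obtain
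$$
\|g\|_{L^m(J)}^2\leq c\,\delta^{-1}\|g\|_{L^2(J)}^2+c\int_0^\delta\int_J\frac{|g(x+h)-g(x)|^2}{h^{1+2s}}\,dx\,dh.
$$
We apply this to $V$ on each segment $\ell_i(\rho,y)$ and integrate in $y$. Since $\jb{\nabla u}^{p/2}\leq c(1+|V|)$ and $2s<1$, estimate \eqref{eq:half} and Young's inequality give
$$
\mathcal N(\rho)\leq c\,\delta^{-2}\mathcal E^q\mathcal N(R)^{1/p}\leq\tfrac12\mathcal N(R)+c\,(R-\rho)^{-\frac{2p}{p-1}}\mathcal E^{\frac{qp}{p-1}}.$$
The absorption uses only $p>1$. As $\mathcal N$ is bounded, iteration along a geometric sequence of radii (see \cite[Lemma~6.1]{Giu}) yields \eqref{eq:N}.

\step4 Conclusion. Let $E(r):=\int_{Q_r}G$. By \eqref{eq:energy} with $\xi=0$ and by \eqref{eq:G},
$$
E(r)\leq c\Bigl(E'(r)\int_{S_r}\jb{\nabla u}^q\Bigr)^{1/2}\qquad\mbox{for almost every $r$}.
$$
We have $\int_{1/4}^{1/2}\|\jb{\nabla u}\|_{L^q(S_r)}^p\,dr\leq\mathcal N(\frac12)$. Hence $\int_{S_r}\jb{\nabla u}^q\leq c\,\mathcal N(\frac12)^{q/p}$ on a subset of $(\frac14,\frac12)$ of measure at least $\frac18$. Lemma~\ref{L:ode} with $\beta=2$ and \eqref{eq:N} complete the proof.
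\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:est}]
We keep the normalization \eqref{eq:normal}, so the case $q\leq3p$ has become $q=3p$. Step~1 proves (i), and Steps~2--4 prove (ii).

\step1 Approximation. By translation and scaling we may assume $Q_1\Subset\Omega$, and it suffices to show $V\in W^{1,2}(Q_{1/4})$. Let $\bar u_j$ be the mollification of $u$ at scale $1/j$, and set
$$
F_j(\xi):=F(\xi)+\e_j(\jb{\xi}^q-1),\qquad\e_j:=\frac1j\Bigl(\int_{Q_1}\jb{\nabla\bar u_j}^q\Bigr)^{-1}.
$$
Let $u_j$ minimize $\int_{Q_1}F_j(\nabla w)$ among $w\in\bar u_j+W_0^{1,q}(Q_1;\R^N)$. Each $F_j$ satisfies \eqref{ass} with both exponents equal to $q\geq2$ and with constants depending on $j$. The classical difference quotient argument therefore gives $\jb{\nabla u_j}^{\frac{q-2}2}\nabla^2u_j\in L^2_\loc(Q_1)$, see \cite[Chapter~8]{Giu}. So $u_j$ is a strong solution for $F_j$. In addition, $F_j$ satisfies \eqref{eq:normal} and \eqref{ass}, with the exponents $p,q$ and with constants independent of $j$. By minimality and Jensen's inequality,
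$$
\limsup_{j\to\infty}\int_{Q_1}F(\nabla u_j)\leq\limsup_{j\to\infty}\int_{Q_1}F_j(\nabla\bar u_j)\leq\int_{Q_1}F(\nabla u).
$$
Thus a subsequence of $(u_j)$ converges weakly in $W^{1,p}(Q_1)$ to some $\tilde u\in u+W_0^{1,p}(Q_1;\R^N)$ whose energy is at most that of $u$. Strict convexity and the minimality of $u$ force $\tilde u=u$.

By Proposition~\ref{P:apriori} and \eqref{eq:G}, the sequence $V_p(\nabla u_j)$ is bounded in $W^{1,2}(Q_{1/4})$. A further subsequence converges weakly in this space and almost everywhere. Then $\nabla u_j$ converges almost everywhere, necessarily to $\nabla u$, and so $V\in W^{1,2}(Q_{1/4})$. Consequently $\nabla u\in L^q_\loc(\Omega)$, the Euler--Lagrange system holds, and $u$ is a strong solution.

\step2 Two differential inequalities. For $Q_r(x)\Subset\Omega$ set
$$
E(x,r):=\int_{Q_r(x)}G,\qquad M(x,r):=1+\biggl|\fint_{S_r(x)}V\biggr|,\qquad\gamma:=\frac{q-p}p\geq2.
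$$
Both functions are continuous in $x$ (for $M$ by the trace theorem) and locally absolutely continuous in $r$. We fix $x$ and claim that, for almost every $r$ with $E(r)\leq1$,
\begin{equation}\label{eq:system}
|rM'(r)|\leq c\,(rE'(r))^{1/2}\qquad\mbox{and}\qquad E(r)\leq c\,M(r)^\gamma\,rE'(r).
\end{equation}
The second inequality is a nonlinear version of the argument of Piccinini and Spagnolo \cite{PS72}.

By \eqref{eq:G} and H\"older's inequality,
\begin{equation}\label{eq:osc}
\int_{S_r}|\nabla V|\leq c\,(rE'(r))^{1/2}.
\end{equation}
Differentiating $\fint_{S_r(x)}V=\fint_{S_1(0)}V(x+r\,\cdot)$ gives the first inequality. The second one is trivial if $rE'(r)\geq1$. Otherwise \eqref{eq:osc} shows that the oscillation of $V$ on $S_r$ is at most $c$, so $\jb{\nabla u}^{p/2}$ is comparable to $M(r)$ everywhere on $S_r$. We use \eqref{eq:energy} with $\xi$ the mean of $\nabla u$ on $S_r$, followed by \eqref{eq:G}:
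$$
E(r)\leq\int_{S_r}|\nabla\sigma|\int_{S_r}|\nabla^2u|\leq c\,M(r)^{\frac{q-2}p}M(r)^{\frac{2-p}p}\Bigl(\int_{S_r}G^{1/2}\Bigr)^2\leq c\,M(r)^\gamma\,rE'(r).
$$

\step3 A regularity criterion. We claim that there is $\e_0=\e_0(N,p,q,\nu,L)\in(0,1]$ such that $\nabla u$ is H\"older continuous near $x_0$ whenever
\begin{equation}\label{eq:criterion}
M(x_0,R)^{\gamma-2}E(x_0,R)<\e_0\qquad\mbox{for some $R$ with $Q_R(x_0)\Subset\Omega$}.
\end{equation}
By continuity, \eqref{eq:criterion} holds with the same $R$ for all $x$ in a neighborhood $U$ of $x_0$, on which we may assume $M(\cdot,R)\leq M_0$. Fix $x\in U$. Then $E\leq1$ on $(0,R]$. At almost every $r$ with $E(r)>0$, the inequalities \eqref{eq:system} give
$$
|M'|\leq c\,\frac{E'}{(rE')^{1/2}}\leq c\,M^{\gamma/2}\frac{E'}{E^{1/2}}.
$$
On the interval where $E$ vanishes, $M$ is constant. Integrating, we obtain
$$
\int_{M(R)}^{M(r)}\lambda^{-\gamma/2}\,d\lambda\leq c\,E(R)^{1/2}\leq c\,\e_0^{1/2}M(R)^{1-\gamma/2}\qquad\mbox{for all $r\in(0,R)$}.
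$$
On the other hand, $\int_{M(R)}^{2M(R)}\lambda^{-\gamma/2}\,d\lambda\geq2^{-\gamma/2}M(R)^{1-\gamma/2}$. For $\e_0$ small it follows that $M(r)\leq2M_0$ for all $r\in(0,R)$. The second inequality in \eqref{eq:system} now yields $E(x,r)\leq(r/R)^{2\alpha}$, with $\alpha\in(0,1)$ independent of $x\in U$. By \eqref{eq:G} and Morrey's Dirichlet growth theorem, $V$ is H\"older continuous near $x_0$, and hence so is $\nabla u$.

\step4 The singular set. Let $\Sigma$ be the set of points $x_0\in\Omega$ at which \eqref{eq:criterion} fails. It is relatively closed. If $q=3p$, then $\gamma=2$ and \eqref{eq:criterion} only asks for $E(x_0,R)<\e_0$. This holds at every point for small $R$ because $G\in L^1_\loc$. Hence $\Sigma=\emptyset$.

For general $q$, let $x_0\in\Sigma$ and fix $R$ with $E(x_0,R)\leq1$. The first inequality in \eqref{eq:system} and H\"older's inequality give $M(x_0,r)\leq M(x_0,R)+c\,(\log\frac Rr)^{1/2}$. Since $E(x_0,r)\geq\e_0M(x_0,r)^{2-\gamma}$, we get $r^{-s}\int_{Q_r(x_0)}G\to\infty$ as $r\to0$, for every $s>0$. For $G\in L^1_\loc$ and $s\in(0,2)$, the points with this property form an $\mathcal H^s$-null set, see \cite[Section~2.4.3]{EG}.
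\end{proof}

\section{Counterexample, proof of Theorem~\ref{T:negative}}

We first find a convex function with the required gradient along the image of $\nabla u$. The following lemma, proved in the appendix, then makes it smooth and controls its Hessian.

\begin{lemma}[Smoothing]\label{L:smooth}
Let $p>1$ and $q\geq p+1$. Let $\Theta:\R^n\to\R$ be convex and let $\Gamma\subset\R^n$ be closed. Assume that, for some $C_0\geq1$:
\begin{enumerate}
\item[(a)] for every $R\geq1$, $\Theta$ is Lipschitz on $B_R$ with constant $C_0R^{p-1}$;
\item[(b)] $\Theta$ is smooth in a neighborhood of $\Gamma$;
\item[(c)] $\Theta(\zeta)\leq\Theta(\xi)+D\Theta(\xi)\cdot(\zeta-\xi)+C_0\jb{\xi}^{q-2}|\zeta-\xi|^2$ whenever $\xi\in\Gamma$ and $|\zeta-\xi|\leq1$.
\end{enumerate}
Then for every $\e>0$ there exist $C<\infty$ and $\widetilde\Theta\in C^\infty(\R^n)$ such that $\widetilde\Theta=\Theta$ near $\Gamma$ and, for all $\xi\in\R^n$,
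$$
|\widetilde\Theta(\xi)|\leq C\jb{\xi}^p,\qquad-\e\jb{\xi}^{p-2}\,\mathrm{Id}\leq D^2\widetilde\Theta(\xi)\leq C\jb{\xi}^{q-2}\,\mathrm{Id}.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:negative}]
We take $N=4$. For larger $N$, one appends zero components to $u$, $v$, $X$ and $Y$ below, and the proof is unchanged. Set
$$
b:=a(p-1),\qquad K:=\frac2{1-ap}.
$$
The assumption $q>3p$ means $a+b=ap<1$. In particular, $a,b\in(0,1)$.

Let $\partial:=\partial_1-i\partial_2$ and $\bar\partial:=\partial_1+i\partial_2$. For $w=(w^1,w^2)$ with values in $\C^2$ we represent the gradient by
$$
\nabla w=(\partial w^1,\bar\partial w^1,\partial w^2,\bar\partial w^2)\in\C^4\cong\R^8.
$$
This is an invertible linear change of coordinates on $\R^{4\times2}$, so it affects only the constants in \eqref{ass} and \eqref{eq:standard}. We write $z=e^{-t}e^{i\theta}$. For a function of the form $w=|z|e^{ik\theta}g(t)$ one computes
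\begin{equation}\label{eq:modes}
\partial w=\bigl((1+k)g-g'\bigr)e^{i(k-1)\theta},\qquad\bar\partial w=\bigl((1-k)g-g'\bigr)e^{i(k+1)\theta}.
\end{equation}
Along with $u=(|z|e^{i\theta}t^a,|z|e^{2i\theta}t^{a-1})$ we consider the stream function
$$
v:=(|z|e^{i\theta}t^b,\ K|z|e^{2i\theta}t^b),
$$
and we set $X:=\nabla u$ and $Y:=(\partial v^1,-\bar\partial v^1,\partial v^2,-\bar\partial v^2)$. Both $u$ and $v$ belong to $W^{1,m}(B_{1/2})$ for all $m<\infty$. For a complex-valued test function $\varphi$, the integrals $\int\partial v^l\,\overline{\partial\varphi}$ and $\int\bar\partial v^l\,\overline{\bar\partial\varphi}$ both equal $-\int v^l\Delta\bar\varphi$. Hence
\begin{equation}\label{eq:divfree}
\int Y\cdot\nabla\varphi\,dx=0\qquad\mbox{for all $\varphi\in C_c^\infty(B_{1/2};\C^2)$}.
\end{equation}
Our goal is to find $F$ with $DF(X)=Y$ near the origin. By \eqref{eq:modes},
$$
X=(X_0,X_2e^{2i\theta},X_1e^{i\theta},X_3e^{3i\theta}),\qquad Y=(Y_0,Y_2e^{2i\theta},Y_1e^{i\theta},Y_3e^{3i\theta}),
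$$
with the real coefficients
\begin{equation}\label{eq:XY}
\begin{aligned}
X_0&=t^a\bigl(2-\tfrac at\bigr),&\qquad Y_0&=t^b\bigl(2-\tfrac bt\bigr),\\
X_1&=t^{a-1}\bigl(3+\tfrac{1-a}t\bigr),&Y_1&=Kt^b\bigl(3-\tfrac bt\bigr),\\
X_2&=-at^{a-1},&Y_2&=bt^{b-1},\\
X_3&=-t^{a-1}\bigl(1-\tfrac{1-a}t\bigr),&Y_3&=Kt^b\bigl(1+\tfrac bt\bigr).
\end{aligned}
\end{equation}
We regard $X$ and $Y$ as functions on the half-cylinder $\mathcal M:=[t_0,\infty)\times\R/2\pi\mathbb Z$, where $t_0\geq2$ is fixed in Step~1. For points $P=(t,\theta)$ and $P'=(s,\vartheta)$ of $\mathcal M$ we write
$$
T:=\max\{s,t\},\qquad\varrho^2:=(t-s)^2+|e^{i\theta}-e^{i\vartheta}|^2.
$$
The constants $c,C>0$ below depend only on $p$ and $q$; in Step~1 they do not depend on $t_0$. From \eqref{eq:XY} we obtain
\begin{equation}\label{eq:bounds}
\begin{gathered}
t^a\leq|X(P)|\leq Ct^a,\qquad|Y(P)|\leq Ct^b,\\
|X(P)-X(P')|\leq CT^{a-1}\varrho,\qquad|Y(P)-Y(P')|\leq CT^b\varrho.
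\end{gathered}
\end{equation}
Indeed, the bounds in the second line follow by differentiation if $\min\{s,t\}\geq T/2$. Otherwise $\varrho\geq T/2$, and they follow from the first line.

\step1 The convexity inequality. Let $\Phi$ be a primitive of $\sum_{j=0}^3Y_jX_j'$, and set
$$
\mathcal B(P,P'):=\Phi(t)-\Phi(s)-Y(P')\cdot(X(P)-X(P')).
$$
We claim that, for $t_0$ sufficiently large,
\begin{equation}\label{eq:convex}
\mathcal B(P,P')\geq c\,T^{ap-2}\varrho^2\qquad\mbox{for all $P,P'\in\mathcal M$}.
\end{equation}
With $\phi:=\theta-\vartheta$ we have $Y(P')\cdot X(P)=\sum_jY_j(s)X_j(t)\cos j\phi$. Therefore $\mathcal B=\mathcal B_{\rm rad}+\mathcal B_{\rm ang}$, where
$$
\mathcal B_{\rm rad}:=\int_s^t\int_s^\tau\sum_{j=0}^3Y_j'(\tau')X_j'(\tau)\,d\tau'\,d\tau,\qquad\mathcal B_{\rm ang}:=\sum_{j=1}^3Y_j(s)X_j(t)(1-\cos j\phi).
$$

\substep{1.1} The radial part. For $j\geq1$ we have $|Y_j'(\tau')|\leq C(\tau')^{b-1}$ and $|X_j'(\tau)|\leq C\tau^{a-2}$. So the term $j=0$ dominates. For $t_0$ large and $\tau,\tau'\in[t_0,T]$,
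$$
\sum_{j=0}^3Y_j'(\tau')X_j'(\tau)\geq\Bigl(4ab-\frac C{t_0}\Bigr)(\tau')^{b-1}\tau^{a-1}\geq2ab\,T^{ap-2}.
$$
Hence, for either order of $s$ and $t$,
\begin{equation}\label{eq:rad}
\mathcal B_{\rm rad}\geq ab\,T^{ap-2}(t-s)^2.
\end{equation}

\substep{1.2} Nearby radii. Suppose $|t/s-1|\leq\delta:=\frac12(1-ap)$. The products $Y_2(s)X_2(t)$ and $Y_3(s)X_3(t)$ are negative, and $1-\cos j\phi\leq j^2(1-\cos\phi)$. Thus
$$
\mathcal B_{\rm ang}\geq(1-\cos\phi)\bigl(Y_1(s)X_1(t)+4Y_2(s)X_2(t)+9Y_3(s)X_3(t)\bigr).
$$
The leading terms of the first and third summands cancel:
\begin{align*}
Y_1(s)X_1(t)+9Y_3(s)X_3(t)&=Ks^bt^{a-1}\Bigl(\frac{12(1-a)}t-\frac{12b}s+\frac{8b(1-a)}{st}\Bigr)\\
&\geq12Ks^bt^{a-2}\bigl(1-a-b(1+\delta)\bigr)\geq6K(1-ap)s^bt^{a-2}=12s^bt^{a-2}.
\end{align*}
Since $ab\leq1$ and $t/s\leq\frac32$, we also have $4Y_2(s)X_2(t)=-4ab\,s^{b-1}t^{a-1}\geq-6s^bt^{a-2}$. Therefore
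$$
\mathcal B_{\rm ang}\geq6s^bt^{a-2}(1-\cos\phi)\geq c\,T^{ap-2}|e^{i\theta}-e^{i\vartheta}|^2.
$$
Together with \eqref{eq:rad}, this gives \eqref{eq:convex}.

\substep{1.3} Distant radii. Suppose $|t/s-1|>\delta$. Then $|t-s|\geq\delta T/2$, so \eqref{eq:rad} gives $\mathcal B_{\rm rad}\geq c\,T^{ap}$, while
$$
|\mathcal B_{\rm ang}|\leq Cs^bt^{a-1}\leq\frac C{t_0}T^{ap}.
$$
For $t_0$ large we get $\mathcal B\geq\frac12\mathcal B_{\rm rad}$ and $\varrho^2\leq2(t-s)^2$, and \eqref{eq:convex} follows from \eqref{eq:rad}. From now on $t_0$ is fixed.

\step2 Splitting off the elliptic part. Let $H(\xi):=\jb{\xi}^p$. We use the elementary bound
$$
\int_0^1\jb{\zeta+\lambda(\xi-\zeta)}^{p-2}\,d\lambda\leq C(1+|\xi|+|\zeta|)^{p-2},
$$
which holds for all $p>1$. With \eqref{eq:bounds} it gives, for $\xi=X(P)$ and $\zeta=X(P')$,
$$
0\leq H(\xi)-H(\zeta)-DH(\zeta)\cdot(\xi-\zeta)\leq CT^{ap-2}\varrho^2,\qquad|DH(\xi)-DH(\zeta)|\leq CT^{b-1}\varrho.
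$$
For $\mu>0$ define the slopes $Z(P):=Y(P)-\mu DH(X(P))$ and the affine functions
$$
\ell_P(\xi):=\Phi(t)-\mu H(X(P))+Z(P)\cdot(\xi-X(P)).
$$
By \eqref{eq:convex} we can fix $\mu$ so small that $\ell_P(X(P))-\ell_{P'}(X(P))\geq c\,T^{ap-2}\varrho^2$. Moreover, $|Z(P)|\leq Ct^b$ and $|Z(P)-Z(P')|\leq CT^b\min\{\varrho,1\}$. Hence, for all $P,P'\in\mathcal M$ and $\xi\in\R^8$,
\begin{equation}\label{eq:ell}
\ell_{P'}(\xi)-\ell_P(\xi)\leq-c\,T^{ap-2}\varrho^2+CT^b\min\{\varrho,1\}\,|\xi-X(P)|.
\end{equation}

\step3 A convex extension. Set
$$
\Theta(\xi):=\sup_{P'\in\mathcal M}\ell_{P'}(\xi),\qquad\Gamma:=\{X(t,\theta)\,:\,t\geq t_0+1\}.
$$
The set $\Gamma$ is closed because $|X|\to\infty$ as $t\to\infty$. We verify the assumptions of Lemma~\ref{L:smooth}; note that $q>3p>p+1$.

\substep{3.1} Proof of (a). We apply \eqref{eq:ell} with $P=(t_0,0)$. For $s\geq2t_0$, the right-hand side is at most $s^b(-cs^a+C\jb{\xi})$. Hence there is $C_1$ such that the supremum defining $\Theta(\xi)$ is attained, and is attained only at points $P'$ with
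\begin{equation}\label{eq:active}
s^a\leq C_1\jb{\xi}.
\end{equation}
At such points $|Z(P')|\leq C\jb{\xi}^{p-1}$. So $\Theta$ is finite and convex, and (a) holds.

\substep{3.2} Proof of (b). Let $P=(t,\theta)$ with $t\geq t_0+1$. By \eqref{eq:ell}, the smooth function $P'\mapsto\ell_{P'}(X(P))$ has a unique maximum at the interior point $P'=P$, and its Hessian there is negative definite. By \eqref{eq:active}, the maximum points of $P'\mapsto\ell_{P'}(\xi)$ stay in a compact set for $\xi$ near $X(P)$, so they converge to $P$ as $\xi\to X(P)$. By the implicit function theorem, the maximum point is unique and depends smoothly on $\xi$ near $X(P)$. This proves (b). Since $\ell_P$ touches $\Theta$ from below at $X(P)$, we also obtain
\begin{equation}\label{eq:jet}
\Theta(X(P))=\ell_P(X(P)),\qquad D\Theta(X(P))=Z(P).
\end{equation}

\substep{3.3} Proof of (c). Let $P$ be as in Substep~3.2 and $|\zeta-X(P)|\leq1$. Choose $P'$ with $\Theta(\zeta)=\ell_{P'}(\zeta)$. By \eqref{eq:active} and \eqref{eq:bounds}, $T^a\leq C\jb{X(P)}$. Now \eqref{eq:ell} and Young's inequality give
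$$
\Theta(\zeta)-\ell_P(\zeta)\leq CT^{2b+2-ap}|\zeta-X(P)|^2.
$$
Since $a(q-p)=2$, the exponent equals $a(p-2)+2=a(q-2)>0$. In view of \eqref{eq:jet}, this is (c).

\step4 Conclusion. We have $D^2H(\xi)\geq c_p\jb{\xi}^{p-2}\mathrm{Id}$ with $c_p:=p\min\{1,p-1\}$. Let $\widetilde\Theta$ be given by Lemma~\ref{L:smooth} with $\e=\frac12\mu c_p$, and set
$$
F:=\widetilde\Theta+\mu H.
$$
Then $F$ is smooth and satisfies \eqref{ass} and $|F(\xi)|\leq C\jb{\xi}^p$. The lower bound in \eqref{ass} implies $F(\xi)\geq c\jb{\xi}^p-C$, so \eqref{eq:standard} holds after adding a constant to $F$. By \eqref{eq:jet},
$$
DF(\nabla u)=Z+\mu DH(X)=Y\qquad\mbox{in $B_{r_0}\setminus\{0\}$},\qquad r_0:=e^{-t_0-1}.
$$
Let $\Omega'\Subset B_{r_0}$ and $\varphi\in W_0^{1,1}(\Omega';\R^4)$ with $\int_{\Omega'}F(\nabla u+\nabla\varphi)<\infty$. Then $\nabla\varphi\in L^p$ by \eqref{eq:standard}. Since $Y\in L^m$ for all $m<\infty$, mollification shows that \eqref{eq:divfree} holds for $\varphi$. By convexity,
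$$
\int_{\Omega'}F(\nabla u+\nabla\varphi)\,dx\geq\int_{\Omega'}F(\nabla u)\,dx+\int_{\Omega'}Y\cdot\nabla\varphi\,dx=\int_{\Omega'}F(\nabla u)\,dx.
$$
Thus $u$ is a local minimizer in $B_{r_0}$, and its gradient tends to infinity at the origin by \eqref{eq:bounds}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{L:smooth}}

\begin{proof}[Proof of Lemma~\ref{L:smooth}]
On each annulus of a geometric sequence we regularize $\Theta$ by a sup-inf convolution of the type introduced by Lasry and Lions \cite{LL86}. We then glue the pieces and mollify. We may assume $\Theta(0)=0$. Let $\kappa\geq3$ be a parameter, to be fixed in Step~3, and let
$$
A_j:=\{\xi\in\R^n\,:\,\kappa^{j-1}\leq\jb{\xi}\leq\kappa^{j+1}\},\qquad j\geq0.
$$
Constants denoted by $C$ depend only on $n,p,q,C_0$. Constants denoted by $C_\kappa$ may also depend on $\kappa$.

\step1 Regularization on $A_j$. Let $\widehat\Theta_j$ be the supremum of all affine functions that support $\Theta$ at some point of $B_{3\kappa^{j+1}}$. Then $\widehat\Theta_j\leq\Theta$, with equality on this ball. By (a), $\widehat\Theta_j$ is globally Lipschitz with constant $L_j:=C_0(3\kappa^{j+1})^{p-1}$. Since $q-2\geq p-1$, we can choose $\Lambda_j:=C_\kappa\kappa^{j(q-2)}$ such that, for all $j\geq0$,
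\begin{equation}\label{eq:Lambda}
\Lambda_j\geq L_j^2\kappa^{-(j-1)p},\qquad\Lambda_j\geq8L_j,\qquad\Lambda_j\geq4C_0\jb{\xi}^{q-2}\quad\mbox{for $\xi\in A_j$}.
\end{equation}
Define
\begin{equation}\label{eq:LL}
\Theta_j(\xi):=\inf_{\eta\in\R^n}\sup_{\zeta\in\R^n}\Bigl(\widehat\Theta_j(\zeta)-\frac{\Lambda_j}2|\zeta-\eta|^2+\frac{\Lambda_j}2|\xi-\eta|^2\Bigr).
\end{equation}
The function $\eta\mapsto\sup_{\zeta}(\widehat\Theta_j(\eta+\zeta)-\frac{\Lambda_j}2|\zeta|^2)$ is finite and convex, and $\Theta_j$ is its Moreau envelope. Hence $\Theta_j\in C^{1,1}$, and $0\leq D^2\Theta_j\leq\Lambda_j\mathrm{Id}$ almost everywhere. The choices $\zeta=\xi$ and $\eta=\xi$ in \eqref{eq:LL} give, respectively,
$$
\Theta_j\geq\widehat\Theta_j\qquad\mbox{and}\qquad\Theta_j\leq\widehat\Theta_j+\frac{L_j^2}{2\Lambda_j}\leq\widehat\Theta_j+\kappa^{(j-1)p}.
$$
For $\xi\in A_j$ we thus have $|\Theta_j|\leq C\jb{\xi}^p$ on the ball of radius $\jb{\xi}$ around $\xi$. By convexity,
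\begin{equation}\label{eq:Thetaj}
|\Theta_j(\xi)|\leq C\jb{\xi}^p,\qquad|D\Theta_j(\xi)|\leq C\jb{\xi}^{p-1}\qquad\mbox{for $\xi\in A_j$},
\end{equation}
with $C$ independent of $\kappa$.

\step2 We claim that $\Theta_j=\Theta$ near every $\xi_0\in\Gamma\cap A_j$. For $\xi$ near $\xi_0$ consider the paraboloid
$$
\Pi_\xi(\zeta):=\Theta(\xi)+D\Theta(\xi)\cdot(\zeta-\xi)+\frac{\Lambda_j}2|\zeta-\xi|^2.
$$
We use (c) for $|\zeta-\xi_0|\leq1$ and the Lipschitz bound on $\widehat\Theta_j$ for $|\zeta-\xi_0|\geq1$. With \eqref{eq:Lambda} this gives
\begin{equation}\label{eq:margin}
\Pi_{\xi_0}(\zeta)-\widehat\Theta_j(\zeta)\geq\frac{\Lambda_j}4|\zeta-\xi_0|^2\qquad\mbox{for all $\zeta\in\R^n$}.
\end{equation}
In particular, $D^2\Theta(\xi_0)\leq\frac12\Lambda_j\mathrm{Id}$. By (b), there is $\delta>0$ with $D^2\Theta\leq\Lambda_j\mathrm{Id}$ on $B_\delta(\xi_0)$. Hence $\widehat\Theta_j\leq\Pi_\xi$ on $B_\delta(\xi_0)$ for all $\xi\in B_\delta(\xi_0)$. The difference $\Pi_\xi-\Pi_{\xi_0}$ is affine, and its coefficients tend to zero as $\xi\to\xi_0$. So \eqref{eq:margin} shows that $\widehat\Theta_j\leq\Pi_\xi$ also outside $B_\delta(\xi_0)$, provided $\xi$ is close enough to $\xi_0$. For such $\xi$, the choice $\eta=\xi-D\Theta(\xi)/\Lambda_j$ in \eqref{eq:LL} yields
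$$
\Theta_j(\xi)\leq\Theta(\xi)+\sup_\zeta\bigl(\widehat\Theta_j(\zeta)-\Pi_\xi(\zeta)\bigr)\leq\Theta(\xi)=\widehat\Theta_j(\xi)\leq\Theta_j(\xi).
$$

\step3 Gluing. Fix $\chi\in C_c^\infty((-1,1);[0,1])$ with $\sum_{j\in\mathbb Z}\chi(\cdot-j)=1$, and set
$$
\chi_j(\xi):=\chi\Bigl(\frac{\log\jb{\xi}}{\log\kappa}-j\Bigr),\qquad\Psi:=\sum_{j\geq0}\chi_j\Theta_j.
$$
The $\chi_j$ form a partition of unity, $\chi_j$ is supported in $A_j$, and at most two of them are nonzero at any point. Moreover,
$$
\jb{\xi}|D\chi_j(\xi)|+\jb{\xi}^2|D^2\chi_j(\xi)|\leq\frac C{\log\kappa}.
$$
By \eqref{eq:Thetaj}, $\Psi\in C^{1,1}_\loc$ satisfies $|\Psi|\leq C\jb{\xi}^p$ and
$$
\Bigl|D^2\Psi-\sum_{j\geq0}\chi_jD^2\Theta_j\Bigr|\leq\frac C{\log\kappa}\jb{\xi}^{p-2}\qquad\mbox{almost everywhere}.
$$
We fix $\kappa$ so large that $C/\log\kappa\leq\e/4$. Then
\begin{equation}\label{eq:Psi}
-\frac\e4\jb{\xi}^{p-2}\mathrm{Id}\leq D^2\Psi\leq C_\kappa\jb{\xi}^{q-2}\mathrm{Id}\qquad\mbox{almost everywhere}.
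\end{equation}
By Step~2 and (b), there is an open set $U\supset\Gamma$ on which $\Psi=\Theta$ is smooth.

\step4 Mollification. Let $(\psi_i)_{i\geq1}$ be a locally finite smooth partition of unity on $\R^n$ with compact supports, each contained in $U$ or in $\R^n\setminus\Gamma$. If $\operatorname{supp}\psi_i\subset U$, let $\Psi_i:=\Psi$. Otherwise let $\Psi_i$ be the mollification of $\Psi$ at a scale $\delta_i>0$. The function $\widetilde\Theta:=\sum_i\psi_i\Psi_i$ is smooth and equals $\Theta$ near $\Gamma$. Since $\sum_i\psi_i=1$,
$$
\Bigl|D^2\widetilde\Theta-\sum_i\psi_iD^2\Psi_i\Bigr|\leq\sum_i\Bigl(2|D\psi_i||D\Psi_i-D\Psi|+|D^2\psi_i||\Psi_i-\Psi|\Bigr).
$$
Mollifications of $\Psi$ converge to $\Psi$ in $C^1_\loc$. We can therefore choose each $\delta_i$ so small that, on $\operatorname{supp}\psi_i$, the $i$-th term on the right is at most $2^{-i-1}\e\jb{\xi}^{p-2}$, the difference $|\Psi_i-\Psi|$ is at most $1$, and $\Psi_i$ satisfies \eqref{eq:Psi} with both constants doubled. Then $\widetilde\Theta$ has all the required properties.
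\end{proof}

\begin{thebibliography}{99}

\bibitem{BS20} P.\ Bella and M.\ Sch\"affner, On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth. \textit{Anal.\ PDE} {\bf 13} (2020), no.~7, 2241--2257.

\bibitem{BS21} P.\ Bella and M.\ Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations. \textit{Comm.\ Pure Appl.\ Math.} {\bf 74} (2021), no.~3, 453--477.

\bibitem{BS22} P.\ Bella and M.\ Sch\"affner, Local boundedness for $p$-Laplacian with degenerate coefficients. \textit{arXiv:2209.05976}.

\bibitem{BS24} P.\ Bella and M.\ Sch\"affner, Lipschitz bounds for integral functionals with $(p,q)$-growth conditions. \textit{Adv.\ Calc.\ Var.}, doi:10.1515/acv-2022-0016; \textit{arXiv:2202.12999}.

\bibitem{BF03} M.\ Bildhauer and M.\ Fuchs, Twodimensional anisotropic variational problems. \textit{Calc.\ Var.\ Partial Differential Equations} {\bf 16} (2003), no.~2, 177--186.

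\bibitem{CKP14} M.\ Carozza, J.\ Kristensen and A.\ Passarelli di Napoli, Regularity of minimizers of autonomous convex variational integrals. \textit{Ann.\ Sc.\ Norm.\ Super.\ Pisa Cl.\ Sci.\ (5)} {\bf 13} (2014), no.~4, 1065--1089.

\bibitem{DKK} C.\ De Filippis, L.\ Koch and J.\ Kristensen, Quantified Legendreness and the regularity of minima. \textit{Arch.\ Ration.\ Mech.\ Anal.} {\bf 248} (2024), Paper No.~69.

\bibitem{DPV} E.\ Di Nezza, G.\ Palatucci and E.\ Valdinoci, Hitchhiker's guide to the fractional Sobolev spaces. \textit{Bull.\ Sci.\ Math.} {\bf 136} (2012), no.~5, 521--573.

\bibitem{ELM99} L.\ Esposito, F.\ Leonetti and G.\ Mingione, Higher integrability for minimizers of integral functionals with $(p,q)$ growth. \textit{J.\ Differential Equations} {\bf 157} (1999), no.~2, 414--438.

\bibitem{EG} L.\ C.\ Evans and R.\ F.\ Gariepy, \textit{Measure theory and fine properties of functions}. CRC Press, Boca Raton, 1992.

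\bibitem{GM} M.\ Giaquinta and L.\ Martinazzi, \textit{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, second edition. Edizioni della Normale, Pisa, 2012.

\bibitem{Giu} E.\ Giusti, \textit{Direct methods in the calculus of variations}. World Scientific, River Edge, 2003.

\bibitem{LL86} J.-M.\ Lasry and P.-L.\ Lions, A remark on regularization in Hilbert spaces. \textit{Israel J.\ Math.} {\bf 55} (1986), no.~3, 257--266.

\bibitem{Mar89} P.\ Marcellini, Regularity of minimizers of integrals of the calculus of variations with nonstandard growth conditions. \textit{Arch.\ Rational Mech.\ Anal.} {\bf 105} (1989), no.~3, 267--284.

\bibitem{Mar91} P.\ Marcellini, Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions. \textit{J.\ Differential Equations} {\bf 90} (1991), no.~1, 1--30.

\bibitem{MR21} G.\ Mingione and V.\ R\u adulescu, Recent developments in problems with nonstandard growth and nonuniform ellipticity. \textit{J.\ Math.\ Anal.\ Appl.} {\bf 501} (2021), no.~1, Paper No.~125197.

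\bibitem{MS16} C.\ Mooney and O.\ Savin, Some singular minimizers in low dimensions in the calculus of variations. \textit{Arch.\ Ration.\ Mech.\ Anal.} {\bf 221} (2016), no.~1, 1--22.

\bibitem{Mor} C.\ B.\ Morrey, Jr., \textit{Multiple integrals in the calculus of variations}. Springer, New York, 1966.

\bibitem{Nec} J.\ Ne\v cas, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity. In: \textit{Theory of nonlinear operators}, Akademie-Verlag, Berlin, 1977, 197--206.

\bibitem{PS72} L.\ C.\ Piccinini and S.\ Spagnolo, On the H\"older continuity of solutions of second order elliptic equations in two variables. \textit{Ann.\ Scuola Norm.\ Sup.\ Pisa (3)} {\bf 26} (1972), 391--402.

\bibitem{Sch21} M.\ Sch\"affner, Higher integrability for variational integrals with non-standard growth. \textit{Calc.\ Var.\ Partial Differential Equations} {\bf 60} (2021), no.~2, Paper No.~77.

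\bibitem{Sch24} M.\ Sch\"affner, Lipschitz bounds for nonuniformly elliptic integral functionals in the plane. \textit{arXiv:2402.06252}.

\bibitem{SY00} V.\ \v Sver\'ak and X.\ Yan, A singular minimizer of a smooth strongly convex functional in three dimensions. \textit{Calc.\ Var.\ Partial Differential Equations} {\bf 10} (2000), no.~3, 213--221.

\bibitem{SY02} V.\ \v Sver\'ak and X.\ Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals. \textit{Proc.\ Natl.\ Acad.\ Sci.\ USA} {\bf 99} (2002), no.~24, 15269--15276.

\end{thebibliography}
\end{document}
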